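\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title[Open sets without non contractible periodic orbits]{Open sets of Hamiltonian diffeomorphisms without non contractible periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension at least $4$, we construct closed symplectic manifolds with infinite fundamental group that carry a non empty $C^r$-open set of Hamiltonian diffeomorphisms, for $r$ large or infinite, all of whose periodic orbits are contractible. So the generic existence of non contractible periodic orbits, a question raised by Ginzburg and G\"urel and settled positively on surfaces, fails in all higher dimensions. We also construct aspherical manifolds with positive first Betti number on which the rotation set is robustly equal to $\{0\}$. For $r=1$ we prove the opposite: on every closed symplectic manifold that is not simply connected, an open and dense set of Hamiltonian diffeomorphisms have infinitely many non contractible periodic orbits.
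\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorems}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$, with an auxiliary Riemannian metric. We write $\tilde M$ for its universal covering space, $G\simeq\pi_1(M)$ for the covering group, and $[T]\in H_1(M,\Z)$ for the homology class of $T\in G$. The Hamiltonian vector field $X$ of a function $H$ is defined by $dH=\omega(\cdot,X)$. For $1\le r\le\infty$, let $\Diff^r_\omega(M)$ be the group of symplectic diffeomorphisms of class $C^r$, with the $C^r$-topology. Let $\Ham^r_\omega(M)$ be the closure, in this group, of the set of time one maps of smooth time dependent Hamiltonians. It is a Baire space.

Every $f\in\Ham^1_\omega(M)$ has a {\it canonical lift} $\tilde f$ to $\tilde M$, which commutes with $G$ (see Section \ref{ss.lift}). If $z$ belongs to a periodic orbit $O$ of period $q$ and $\tilde z$ is a lift of $z$, then $\tilde f^q(\tilde z)=T(\tilde z)$ for some $T\in G$. We call $T$, which is defined up to conjugacy, the {\it class} of $O$. The orbit is {\it contractible} if $T=\Id$.

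If $u:\tilde M\to\R$ is a primitive of the lift of a closed $1$-form $\beta$, then $u\circ\tilde f-u$ descends to $M$. The {\it rotation vector} $\rot_f(\mu)\in H_1(M,\R)$ of an invariant probability measure $\mu$ is defined by
$$\langle[\beta],\rot_f(\mu)\rangle=\int_M (u\circ\tilde f-u)\,d\mu .$$
These vectors form a convex set, the {\it rotation set} of $f$. It contains $0$, which is the rotation vector of the normalized volume. It also contains $[T]/q$ for every periodic orbit of period $q$ and class $T$.

Under various hypotheses, a single non contractible periodic orbit forces infinitely many periodic orbits (see \cite{Gu}, \cite{GG}, \cite{Or}, and \cite{BSWX} for general closed manifolds). Floer homology does not provide this first orbit. Ginzburg and G\"urel \cite[Section 2.2]{GG} asked how common the maps that possess one are. Taking surfaces as a test case, they noted that no counterexample to generic existence was known, in the $C^1$ or in the $C^\infty$-topology. For surfaces the answer is positive for every $r$. This is due to Le Calvez and Tal \cite{LT} for the torus. For every positive genus, Le Calvez and Sambarino \cite{LS2} found an open and dense set of maps having infinitely many periodic orbits with non zero rotation vector.

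Our main result is that generic existence fails in every higher dimension.

\begin{theorem}\label{t.main}
For every $n\ge2$ there is an integer $r_0$ with the following property. For every $g\ge1$ there exist a closed symplectic manifold $(M,\omega)$ of dimension $2n$, whose fundamental group is free of rank $g$, and, for $r_0\le r\le\infty$, a non empty open set $\mathcal U_r\subset\Ham^r_\omega(M)$, such that every periodic orbit of every $f\in\mathcal U_r$ is contractible.

Moreover, the orbits of $\tilde f$ have uniformly bounded diameter, and the identity belongs to the closure of $\mathcal U_r$.
\end{theorem}

Surfaces of positive genus are aspherical, so one might expect the theorem of \cite{LS2} to extend at least to aspherical manifolds with $H_1(M,\R)\neq\{0\}$. It does not.

\begin{theorem}\label{t.aspherical}
For every $n\ge2$ there exist a closed aspherical symplectic manifold $(M,\omega)$ of dimension $2n$, with $H_1(M,\R)\ne\{0\}$, and, for $r_0\le r\le\infty$, an open set $\mathcal U_r\subset\Ham^r_\omega(M)$ whose closure contains the identity, such that the rotation set of every $f\in\mathcal U_r$ is $\{0\}$.
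\end{theorem}

Some regularity is necessary in these statements. In the $C^1$-topology, generic existence holds on every manifold.

\begin{theorem}\label{t.C1}
Let $(M,\omega)$ be any closed connected symplectic manifold.
\begin{enumerate}
\item For every normal subgroup $N\neq G$, there is an open and dense set $\mathcal O_N\subset\Ham^1_\omega(M)$ whose elements have infinitely many hyperbolic periodic orbits with class outside $N$. If $M$ is not simply connected, the choice $N=\{\Id\}$ gives infinitely many non contractible periodic orbits.
\item For every $f$ in an open and dense subset of $\Ham^1_\omega(M)$, the homology classes of the hyperbolic periodic orbits generate $H_1(M,\Z)$. In particular the rotation set has non empty interior in $H_1(M,\R)$.
\end{enumerate}
\end{theorem}

This allows us to answer a question asked in \cite[Section 1.2]{LS2}.

\begin{corollary}\label{c.surface}
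Let $S$ be a closed surface of positive genus with an area form $\omega$. For every $f$ in a residual subset of $\Ham^1_\omega(S)$, the map induced by $\tilde f$ on each connected finite covering of $S$ has a dense orbit.
\end{corollary}

\begin{remark*}
One form of the question remains open. According to \cite{Pr}, Ginzburg posed the problem of $C^\infty$-generic existence for symplectically aspherical manifolds. Theorem \ref{t.C1} solves the $C^1$ version of this problem, and Theorem \ref{t.aspherical} disproves its homological version. However, the periodic orbits in Theorem \ref{t.aspherical} are not claimed to be contractible. The manifolds of Theorem \ref{t.main} are not symplectically aspherical, since $H^2(G,\R)=\{0\}$ when $G$ is free. Note also that in our examples no non zero multiple of $[\omega]$ is rational.
\end{remark*}

\subsection{A more precise statement}\label{ss.precise}

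Suppose that $n\ge2$. Set $d=2n-1$, $\T^d=\R^d/\Z^d$ and $\delta=1/100$. Fix once and for all a Diophantine vector $\alpha\in\R^d$: there are $\gamma,\tau>0$ such that
\begin{equation}\label{e.dioph}
|k\cdot\alpha-l|\ge\gamma|k|^{-\tau}\quad\text{for all } k\in\Z^d\setminus\{0\},\ l\in\Z .
\end{equation}
Choose a constant $2$-form $\sigma$ on $\R^d$ with kernel $\R\alpha$, and a linear form $\lambda$ such that $\lambda(\alpha)=1$. Then
$$\omega_0=\sigma+dy\wedge\lambda$$
is a symplectic form on $\T^d\times\R$, whose points are written $(x,y)$. The Hamiltonian vector field of the function $y$ is $(\alpha,0)$.

A {\it Diophantine hypersurface} of $M$ is the image of $\T^d\times\{0\}$ by a symplectic embedding of $(\T^d\times[-2\delta,2\delta],\omega_0)$. The image of the whole embedding is its {\it collar}.

Let $(\Sigma_j)_{j\in J}$ be a finite family of Diophantine hypersurfaces with disjoint collars. Its {\it dual graph} has one edge for each $\Sigma_j$ and one vertex for each connected component of $M\setminus\bigcup_j\Sigma_j$. Its {\it kernel} is the normal subgroup $N\subset G$ generated by the loops of $M\setminus\bigcup_j\Sigma_j$. By van Kampen's theorem, $G/N$ is the fundamental group of the dual graph, and so it is free.

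\begin{proposition}\label{p.key}
There is an integer $r_0$, depending only on $n$, with the following property. Let $(\Sigma_j)_{j\in J}$ be a family as above, and suppose that every element of its kernel $N$ vanishes in $H_1(M,\R)$. Then, for $r_0\le r\le\infty$, there is an open set $\mathcal U_r\subset\Ham^r_\omega(M)$, whose closure contains the identity, such that for every $f\in\mathcal U_r$:
\begin{enumerate}
\item the orbits of the map $\hat f$ induced by $\tilde f$ on $\hat M=\tilde M/N$ have uniformly bounded diameter;
\item the class of every periodic orbit of $f$ belongs to $N$;
\item the rotation set of $f$ is $\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p.manifolds}
Let $n\ge2$ and $g\geq 1$. Each of the following situations occurs for some closed symplectic manifold $M$ of dimension $2n$ and some finite family of Diophantine hypersurfaces with disjoint collars:
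\begin{enumerate}
\item $G$ is free of rank $g$ and the kernel of the family is trivial;
\item $M$ is aspherical, $\dim H_1(M,\R)=7$, and every element of the kernel vanishes in $H_1(M,\R)$.
\end{enumerate}
\end{proposition}

Theorems \ref{t.main} and \ref{t.aspherical} follow at once from these two propositions.

Let us indicate where the ingredients come from. On a surface, KAM circles robustly exclude some homotopy classes. This was observed by Polterovich (see \cite{GG}) and is used in \cite[Section 1.2]{LS2}. They cannot exclude all classes, because a non separating circle is itself non zero in homology. In higher dimension a non separating hypersurface can be homotopically trivial at the level of loops, and this is what we exploit.

The form $\omega_0$ appears in work of Zehnder \cite{Ze} and Herman \cite{He}. The persistence of invariant tori of small codimension for such forms was discovered by Parasyuk \cite{Pa} and by Herman (see \cite{Yo}); we include a proof of the version that we need. The manifolds are built with Gompf's symplectic sum \cite{Go}, and the first construction follows his way of prescribing the fundamental group. Usher \cite{Us} has used symplectic sums to produce hypersurfaces without closed characteristics, in order to obtain infinite Hofer--Zehnder capacity. Theorem \ref{t.C1} relies on the generic transitivity theorem of Arnaud, Bonatti and Crovisier \cite{ABC} and on an adaptation of the closing lemma with time control of Abdenur and Crovisier \cite{AC}.

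\subsection{Organization of the article}

Section \ref{s.prelim} collects the known results that we use. Proposition \ref{p.key} is proved in Section \ref{s.key} and Proposition \ref{p.manifolds} in Section \ref{s.manifolds}. Section \ref{s.C1}, which is independent of these two sections, contains the proofs of Theorem \ref{t.C1} and Corollary \ref{c.surface}.

\section{Preliminaries}\label{s.prelim}

\subsection{The canonical lift}\label{ss.lift}

A smooth Hamiltonian isotopy from the identity to $f$ lifts to an isotopy from the identity of $\tilde M$ to a map $\tilde f$ that commutes with $G$. This map does not depend on the isotopy, because the orbits of a Hamiltonian loop are contractible. This is a standard consequence of the existence of contractible $1$-periodic orbits \cite{FO}.

By the discreteness of the flux group \cite{On}, a Hamiltonian diffeomorphism that is $C^1$-close to the identity is joined to it by a $C^1$-small Hamiltonian isotopy. So the morphism $f\mapsto\tilde f$ is continuous for the $C^1$-topology, and it extends continuously to $\Ham^1_\omega(M)$.

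\subsection{An implicit function theorem}

We use the terminology of Hamilton \cite{Ha}. The spaces of smooth functions on a compact manifold, possibly with boundary, are tame Fr\'echet spaces. Composition and non linear differential operators are smooth tame maps. The next statement is \cite[Part III, Theorem 3.3.1]{Ha}.

\begin{theorem}\label{t.hamilton}
Let $\mathcal X,\mathcal Y,\mathcal Z$ be tame Fr\'echet spaces and $E$ a smooth tame map from a neighborhood of $(0,0)\in\mathcal X\times\mathcal Y$ to $\mathcal Z$, such that $E(0,0)=0$. Suppose that there are smooth tame maps $V(u,v)h\in\mathcal X$, linear in $h\in\mathcal Z$, and $Q(u,v)\{h',h\}\in\mathcal Z$, bilinear in $h',h\in\mathcal Z$, such that
$$D_uE(u,v)\,V(u,v)h=h+Q(u,v)\{E(u,v),h\}.$$
Then, given a neighborhood of $0$ in $\mathcal X$, the equation $E(u,v)=0$ has a solution $u$ in this neighborhood for every $v$ close enough to $0$.
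\end{theorem}

Write $R(x)=x+\alpha$, and write $\langle\varphi\rangle$ for the mean of a function $\varphi$ on $\T^d$. For $\nu\in(1/2,2)$ and $\varphi$ smooth, let $L_\nu\varphi$ be the solution $\eta$ of
$$\nu\eta-\eta\circ R=\varphi-\langle\varphi\rangle,\qquad\langle\eta\rangle=0 .$$
The operator $L_\nu$ multiplies the Fourier coefficient of index $k\neq0$ by $(\nu-e^{2i\pi k\cdot\alpha})^{-1}$. We have $|\nu-e^{i\theta}|^2=(\nu-1)^2+\nu|1-e^{i\theta}|^2$, so by \eqref{e.dioph} this multiplier is $O(|k|^\tau)$, uniformly in $\nu$. As $\partial_\nu L_\nu=-L_\nu^2$, the map $(\nu,\varphi)\mapsto L_\nu\varphi$ is smooth tame.

\subsection{Symplectic sums}\label{ss.sums}

Consider two disjoint symplectic embeddings of a closed connected symplectic manifold $P$ in a possibly disconnected symplectic manifold. Suppose that they have codimension $2$ and trivialized normal bundles. Remove a tubular neighborhood of each image, and glue the two boundaries $P\times S^1$ by the identity of $P$ and a reflection of $S^1$. By \cite[Theorem 1.4]{Go}, the resulting manifold, called the {\it sum}, has a symplectic form that coincides with the original one outside an arbitrarily small neighborhood of the two images.

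Suppose that we sum two connected manifolds $M_0$ and $X$, and that $X\setminus P$ is simply connected. By van Kampen's theorem, the fundamental group of the sum is then the quotient of $\pi_1(M_0)$ by the normal subgroup generated by the image of $\pi_1(P)$.

\subsection{Perturbations and generic properties in the $C^1$-topology}\label{ss.C1tools}

We will use two standard local perturbations.

\begin{lemma}\label{l.elementary}
Let $\mathcal U$ be a neighborhood of $f$ in $\Ham^1_\omega(M)$.
\begin{enumerate}
\item There exist $L>1$ and $\rho>0$ such that the following holds. If finitely many closed balls $B(x_i,L\,\mathrm{dist}(x_i,y_i))$ are pairwise disjoint and have radii smaller than $\rho$, there is a smooth function supported in their union whose time one map $h$ satisfies $h(x_i)=y_i$ for every $i$, and $f\circ h\in\mathcal U$.
\item Let $x$ be a periodic point of period $q$, and fix a Darboux chart centered at $x$. For every symplectic matrix $B$ close enough to $Df^q(x)$, there is $f'\in\mathcal U$ for which $x$ has the same orbit and the same class, and such that $f'^q=B$ near $x$.
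\end{enumerate}
\end{lemma}

For (1), one cuts off linear Hamiltonians in the charts of a finite Darboux atlas; the $C^2$-norm of the result is $O(1/L)$. For (2), one cuts off, in a very small ball, the generating function of the germ $f^{-q}\circ B$.

A {\it cube} of a chart is a set whose image is obtained from $[-1,1]^{2n}$ by a homothety and a translation. For a cube $C$, let $sC$ be the concentric cube that is $s$ times larger. The following is Pugh's algebraic lemma \cite{Pu}, in the form given in \cite[Section 3.1]{AC}.

\begin{lemma}\label{l.pugh}
Let $f$ be a $C^1$-diffeomorphism of $M$ and $\eta\in(0,1)$. There exist $\ell\ge1$ and a covering of $M$ by charts with the following property. Let $C$ be a cube of one of these charts such that $\frac32C$ is contained in the chart, and set
$$\Delta_k(C)=\mathrm{dist}\big(f^k(\tfrac54C),\,M\setminus f^k(\tfrac32C)\big).$$
For all $a,b\in C$ there is a sequence $a_0=a,a_1,\dots,a_\ell=f^\ell(b)$ such that $a_k\in f^k(\frac54C)$ and $\mathrm{dist}(a_k,f^{-1}(a_{k+1}))\le\eta\,\Delta_k(C)$ for $0\le k<\ell$.
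\end{lemma}

Finally, the maps that satisfy the two conditions below form a residual subset $\mathcal G$ of $\Ham^1_\omega(M)$.
\begin{itemize}
\item[(G1):] Every iterate $f^q$, $q\ge1$, has finitely many fixed points, and the stable and unstable manifolds of hyperbolic periodic points are transverse.
\item[(G2):] The map $f$ has a dense orbit, and the transverse homoclinic points of each hyperbolic periodic orbit are dense in $M$.
\end{itemize}
These results are due respectively to Robinson \cite{Ro} and to Arnaud, Bonatti and Crovisier \cite{ABC}. They are stated there for $\Diff^1_\omega(M)$. The perturbations in their proofs are supported in finite unions of disjoint balls, like those of Lemma \ref{l.elementary}, and so they are Hamiltonian. The same proofs therefore apply in $\Ham^1_\omega(M)$, a fact that is also used in \cite{LS2}.

\section{Proof of Proposition \ref{p.key}}\label{s.key}

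Set $A=\T^d\times[-\delta,\delta]$. On $A$, the time one map of the Hamiltonian $y+y^2/2$ is
$$F_*(x,y)=(x+(1+y)\alpha,\,y).$$
The embedding $K_*(x)=(x,0)$ satisfies $F_*\circ K_*=K_*\circ R$. The space $W=\ker\lambda\times\R$ is a complement of $\R(\alpha,0)$ in $\R^{d+1}$.

We begin with a translated torus lemma, of the kind introduced by R\"ussmann and Herman. The frame used in the proof is the usual one (see for instance \cite{LGJV}). The symplectic form plays no role at this stage.

\begin{lemma}\label{l.translated}
There exist an integer $r_0\ge1$ and $\varepsilon\in(0,\delta/4)$ such that the following holds. For every map $\Phi:A\to\R^{d+1}$ of class $C^{r_0}$ with $\|\Phi\|_{C^{r_0}}<\varepsilon$, there exist $t\in W$ and a $C^1$ map $\kappa:\T^d\to\R^{d+1}$ with $\|\kappa\|_{C^1}\le\delta/2$, such that $F=F_*+\Phi$ and $K=K_*+\kappa$ satisfy
\begin{equation}\label{e.translated}
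F\circ K=K\circ R+t .
\end{equation}
This equality holds for the natural lifts to $\R^{d+1}$.
\end{lemma}

\begin{proof}
For smooth $\kappa$ and $\Phi$ close to $0$ and for $t\in W$, set
$$E(\kappa,t,\Phi)=F\circ K-K\circ R-t\in C^\infty(\T^d,\R^{d+1}).$$
This is a smooth tame map that vanishes at the origin. We check the hypothesis of Theorem \ref{t.hamilton} with $u=(\kappa,t)$ and $v=\Phi$. We have
$$D_uE\cdot(\dot\kappa,\dot t)=(DF\circ K)\,\dot\kappa-\dot\kappa\circ R-\dot t .$$

Let $e=(0,\dots,0,1)$. The columns of $DK$ and the vector $e$ form a basis of $\R^{d+1}$ at every point. So we can define $s:\T^d\to\R^d$ and $a:\T^d\to\R$ by
$$(DF\circ K)\,e=(DK\circ R)\,s+a\,e .$$
At the origin, $s=\alpha$ and $a=1$. Set $\nu=\exp\langle\log a\rangle$ and $w=\exp(-L_1\log a)$, so that $aw=\nu\,(w\circ R)$. Let $P$ be the matrix valued function $(DK\,|\,we)$.

Differentiating $E$ with respect to $x$ gives $(DF\circ K)DK=DK\circ R+D_xE$. Hence, if $\dot\kappa=P\binom{\xi}{\eta}$, where $\xi:\T^d\to\R^d$ and $\eta:\T^d\to\R$, then
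\begin{equation}\label{e.linear}
D_uE\cdot(\dot\kappa,\dot t)=(P\circ R)\binom{\xi-\xi\circ R+\eta ws}{\nu\eta-\eta\circ R}-\dot t+(D_xE)\,\xi .
\end{equation}

Let $h\in C^\infty(\T^d,\R^{d+1})$. For $(c,\dot t)\in\R\times W$, define successively
$$\binom{h_1}{h_2}=(P\circ R)^{-1}(h+\dot t),\qquad \eta=c+L_\nu h_2,\qquad \xi=L_1(h_1-\eta ws).$$
The right hand side of \eqref{e.linear} is equal to $h+(D_xE)\xi$ as soon as
$$\langle h_1-\eta ws\rangle=0,\qquad\langle h_2\rangle-(\nu-1)c=0 .$$
This is a system of $d+1$ affine equations in the $d+1$ unknowns $(c,\dot t)$. Its linear part does not depend on $h$. At the origin this linear part is $(c,\dot t)\mapsto\dot t-c(\alpha,0)$, which is invertible by the choice of $W$. So it is invertible on a neighborhood of the origin.

Solving the system defines $Vh=(\dot\kappa,\dot t)$. Both $Vh$ and $\xi$ are linear in $h$, and they are smooth tame as compositions of smooth tame maps. Theorem \ref{t.hamilton} applies, with $Q\{h',h\}=(D_xh')\xi$. We obtain a neighborhood of $0$ in $C^\infty(A,\R^{d+1})$ for whose elements \eqref{e.translated} has a solution with $\|\kappa\|_{C^2}<\delta/2$. This neighborhood contains a set of the form $\{\|\Phi\|_{C^{r_0}}<\varepsilon\}$.

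If $\Phi$ is only of class $C^{r_0}$, approximate it in the $C^{r_0}$-norm by smooth maps. By Ascoli's theorem, a subsequence of the corresponding maps $\kappa$ converges in the $C^1$-norm. The vectors $t$ then converge too, and \eqref{e.translated} passes to the limit.
\end{proof}

Since $\|\kappa\|_{C^1}\le\delta/2$, the torus $K(\T^d)$ is the graph of a function from $\T^d$ to $[-\delta/2,\delta/2]$.

From now on, $M$ and $(\Sigma_j)_{j\in J}$ satisfy the hypothesis of Proposition \ref{p.key}. We choose the metric to be Euclidean on the collars. Let $H:M\to\R$ be a smooth function equal to $y+y^2/2$ on every collar, and let $f_*$ be its time one map. For $r\ge r_0$, choose an open neighborhood $\mathcal V_r$ of $f_*$ in $\Ham^r_\omega(M)$ so small that, for every $f\in\mathcal V_r$:
\begin{itemize}
\item in each collar, $f|_A=F_*+\Phi$ with $\|\Phi\|_{C^{r_0}}<\varepsilon$;
\item the uniform distance from $\tilde f$ to $\tilde f_*$ is smaller than $\delta/4$ and than the injectivity radius of $M$.
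\end{itemize}

\begin{lemma}\label{l.invariant}
Let $f\in\mathcal V_r$ and $j\in J$. The vector $t$ given by Lemma \ref{l.translated} in the collar of $\Sigma_j$ is zero. Consequently the graph $\Sigma_j^f=K(\T^d)$ is invariant by $f$.
\end{lemma}

\begin{proof}
Consider the homotopy from the identity to $f$ that follows the flow of $H$ and then the short geodesics from $f_*(z)$ to $f(z)$. For $k\in\Z^d$ and $x\in\T^d$, let $\Gamma$ be the loop $u\mapsto K(x+uk)$, $u\in\R/\Z$. Let $Z$ be the cylinder swept by $\Gamma$ during the homotopy.

The loop $\Gamma$ is homotopic to a loop disjoint from all the hypersurfaces of the family, so it vanishes in $H_1(M,\R)$. There are therefore an integer $m\ge1$ and a $2$-chain $D$ such that $\partial D=m\Gamma$. For the appropriate orientation of $Z$, the cycle $f(D)-D-mZ$ bounds the chain swept by $D$. Since $f$ preserves $\omega$, we get $\int_Z\omega=0$.

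The cylinder $Z$ is contained in the collar, whose universal covering space is convex. By \eqref{e.translated}, $Z$ is thus homotopic, relative to its boundary, to the concatenation of the two cylinders
$$(s,u)\mapsto K(x+uk+s\alpha),\qquad (s,u)\mapsto K(x+uk+\alpha)+st,$$
where $0\le s\le1$. It follows that
$$\int_0^1\!\!\int_0^1(K^*\omega_0)_{x+uk+s\alpha}(\alpha,k)\,ds\,du+\omega_0\big(t,(k,0)\big)=0 .$$
Let us average this equality over $x\in\T^d$. The mean of the first term is
$$\big\langle\omega_0\big((\alpha,0)+\partial_\alpha\kappa,\ (k,0)+\partial_k\kappa\big)\big\rangle=\sigma(\alpha,k)+\big\langle\omega_0(\partial_\alpha\kappa,\partial_k\kappa)\big\rangle .$$
We have $\sigma(\alpha,k)=0$. The last mean also vanishes: for smooth $\kappa$, two integrations by parts show that it is equal to its opposite, and the $C^1$ case follows by approximation.

Thus $\omega_0(t,(k,0))=0$ for every $k\in\Z^d$. The $\omega_0$-orthogonal of $\R^d\times\{0\}$ is the line $\R(\alpha,0)$, which meets $W$ only at $0$. So $t=0$.
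\end{proof}

\begin{proof}[Proof of Proposition \ref{p.key}]
Cutting $M$ along the $\Sigma_j$ gives finitely many compact manifolds with boundary. By definition of $N$, each of them lifts to $\hat M$. So the connected components of the preimage in $\hat M$ of $M\setminus\bigcup_j\Sigma_j$ have uniformly bounded diameter.

Let $f\in\mathcal V_r$, and call {\it cells} the components of the preimage in $\hat M$ of $M\setminus\bigcup_j\Sigma_j^f$. An isotopy supported in the copies of $A$ carries each $\Sigma_j$ to $\Sigma_j^f$, so the cells also have uniformly bounded diameter. By Lemma \ref{l.invariant}, they are permuted by $\hat f$.

Each cell contains a lift of one of the tori $\T^d\times\{\pm\delta\}$, together with its $\delta/4$-neighborhood. This lifted torus is invariant by the lifted flow of $H$, and so its image by $\hat f$ is contained in this neighborhood. Hence $\hat f$ preserves every cell, which proves (1) for $f\in\mathcal V_r$.

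Let $\mathcal U_r$ be the set of $f\in\Ham^r_\omega(M)$ such that $f^k\in\mathcal V_r$ for some $k\ge1$. It is open. It contains the time $1/k$ map of $H$ for every $k\geq 1$, so its closure contains the identity. Property (1) passes from $f^k$ to $f$, and so it holds on $\mathcal U_r$.

If $T$ is the class of a periodic orbit, then (1) implies that $T$ has a bounded orbit in $\hat M$. So $T$ has finite order in $G/N$. This group is free, which gives (2).

Finally, the periods of a closed $1$-form $\beta$ vanish on $N$. So $\beta$ has a primitive $u$ on $\hat M$, and $u$ is Lipschitz. For every invariant probability measure $\mu$, the numbers
$$k\,\langle[\beta],\rot_f(\mu)\rangle=\int_M(u\circ\hat f^k-u)\,d\mu,\qquad k\ge1,$$
are bounded by (1). This proves (3).
\end{proof}

\begin{remark*}
Lemma \ref{l.invariant} uses only the fact that $f$ is symplectic. So conclusions (1)--(3) hold on a whole neighborhood of $f_*$ in $\Diff^r_\omega(M)$, for the lift of $f$ that is close to $\tilde f_*$.
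\end{remark*}

\section{Proof of Proposition \ref{p.manifolds}}\label{s.manifolds}

The building block is the torus $Y=\T^d\times\R/\Z$ with the form $\omega_0$. For $c\in\R/\Z$ and $i\in\{1,2,3\}$, set
$$\Sigma(c)=\{y=c\},\qquad P_i(c)=\{x_i=0,\ y=c\}.$$
Each $\Sigma(c)$ is a Diophantine hypersurface. By \eqref{e.dioph} we have $\alpha_i\ne0$, so $\sigma$ is non degenerate on the torus $P_i=\{x\in\T^d\,|\,x_i=0\}$. Thus $P_i(c)$ is a symplectic copy of $P_i$, of codimension $2$ in $Y$. We trivialize its normal bundle by means of the decomposition $Y=P_i\times\T^2$, where $\T^2$ has coordinates $(x_i,y)$. All the sums below are performed in neighborhoods so small that the collars we use are not modified.

\subsection{Free fundamental groups}

We need a manifold with which to kill the fundamental group of a torus.

\begin{lemma}\label{l.kummer}
Every torus $P$ of dimension $2n-2$ with a constant symplectic form embeds symplectically, with trivial normal bundle, in a closed symplectic manifold $X$ of dimension $2n$ such that $X\setminus P$ is simply connected.
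\end{lemma}

\begin{proof}
This is the Kummer construction. The quotient $(P\times\T^2)/\pm1$ is symplectic away from finitely many singular points, near which it is isomorphic to $\C^n/\pm1$. Remove a small round neighborhood of each singular point, and collapse the Hopf circles of its boundary $\R P^{2n-1}$. The group $S^1/\pm1$ acts freely on this boundary, so this symplectic cut \cite{Le} produces a closed symplectic manifold $X$. If $z\in\T^2$ satisfies $z\ne-z$ and the neighborhoods are small enough, then $P\times\{z\}$ embeds in $X$ with trivial normal bundle.

The cut replaces cones by disk bundles over $\C P^{n-1}$. Both are simply connected. So $X\setminus P$ has the same fundamental group as $X'/\pm1$, where $X'=P\times(\T^2\setminus\{\pm z\})$.

The involution fixes $(0,0)$. So every loop of $X'/\pm1$ based at the image of this point lifts to a loop of $X'$. The group $\pi_1(X')$ is generated by the coordinate circles of $P\times\{0\}$ and by the loops of $\{0\}\times(\T^2\setminus\{\pm z\})$. In the quotient, a coordinate circle is folded onto an arc, and $\T^2\setminus\{\pm z\}$ becomes a sphere minus a point. Therefore $X'/\pm1$ is simply connected.
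\end{proof}

Take $g$ copies $Y^1,\dots,Y^g$ of $Y$. For $1\le j<g$, sum $P_1(4/5)\subset Y^j$ with $P_1(1/5)\subset Y^{j+1}$. The result $M_0$ is diffeomorphic to $P_1\times S$, where $S$ is the connected sum of $g$ two-dimensional tori. Let $M$ be obtained from $M_0$ by summing each of the $2g$ tori
$$P_1(2/5)\subset Y^j,\qquad P_2(3/5)\subset Y^j,\qquad 1\le j\le g,$$
with a manifold given by Lemma \ref{l.kummer}.

By Section \ref{ss.sums}, $\pi_1(M)$ is obtained from $\pi_1(P_1)\times\pi_1(S)$ by killing the loops of these $2g$ tori. The tori $P_1(2/5)$ kill the first factor. The torus $P_2(3/5)\subset Y^j$ projects onto the simple loop $\Gamma_j=\{y=3/5\}$ of the $j$-th summand of $S$. So $\pi_1(M)$ is the quotient of $\pi_1(S)$ by the normal subgroup generated by $\Gamma_1,\dots,\Gamma_g$. These loops are disjoint and their union does not separate $S$. Hence $\pi_1(M)$ is the fundamental group of a handlebody of genus $g$, which is free of rank $g$.

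The hypersurfaces $\Sigma(1/2)\subset Y^j$ are Diophantine hypersurfaces of $M$ with disjoint collars, and the complement of their union is connected. The dual graph has one vertex and $g$ edges, so $G/N$ is free of rank $g$. A surjective morphism between free groups of the same finite rank is injective. So $N$ is trivial, which proves (1).

\subsection{Aspherical manifolds}

In this subsection we identify $P_1,P_2,P_3$ with the submanifolds $P_1(1/6)$, $P_2(1/2)$, $P_3(5/6)$ of $Y$. The map $-\Id$ is a symplectic automorphism of each $P_i$. Take four copies $Y^1,\dots,Y^4$ of $Y$, and let $M$ be the result of the six sums below. In each of them the two copies of $P_i$ are identified by $\epsilon\,\Id$.
$$\begin{array}{c|cccccc}
\text{torus}&P_1&P_1&P_2&P_2&P_3&P_3\\
\text{copies}&Y^1,Y^2&Y^3,Y^4&Y^1,Y^2&Y^3,Y^4&Y^1,Y^3&Y^2,Y^4\\
\epsilon&+1&+1&-1&-1&+1&-1
\end{array}$$
The manifold $M$ is connected. Our family consists of the twelve copies of $\Sigma(0)$, $\Sigma(1/3)$ and $\Sigma(2/3)$.

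These hypersurfaces cut each $Y^a$ into three slabs, and each slab contains one torus $P_i$. A slab minus a tubular neighborhood of $P_i$ is the product of $P_i$ by a pair of pants. So $M$ is made of twelve aspherical pieces, glued along boundary tori whose fundamental groups inject in those of the pieces. Such a space is aspherical \cite[Section 3]{SW}.

Let us compute the homology. Set $Y_\circ=Y\setminus(P_1\cup P_2\cup P_3)$. The map $H_1(Y_\circ,\R)\to H_1(Y,\R)$ is onto, and its kernel is generated by the meridians of the $P_i$. The $2$-torus $\{x_j=1/2\text{ for all }j\ne i\}$ meets $P_i$ once, transversally, and misses the two other tori. So the meridian of $P_i$ bounds in $Y_\circ$, and the map is an isomorphism.

For $1\le j\le d$, the $j$-th coordinate circle of $\T^d$ therefore defines a class in $H_1(Y_\circ^a,\R)$. Let $e_j^a$ be its image in $H_1(M,\R)$. A sum of $Y^a$ and $Y^b$ along $P_i$ gives the relations $e_j^a=\epsilon\,e_j^b$ for all $j\ne i$. In particular:
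\begin{itemize}
\item for $j\ge3$, we have $e_j^1=e_j^2=-e_j^1$ and $e_j^3=e_j^4=-e_j^3$;
\item for $j=2$, we have $e_2^1=e_2^3=e_2^4=-e_2^2=-e_2^1$;
\item for $j=1$, we have $e_1^1=e_1^3=-e_1^4=e_1^2=-e_1^1$.
\end{itemize}
So all the classes $e_j^a$ vanish. A loop contained in one of the twelve pieces has degree zero in the variable $y$, and so it vanishes in $H_1(M,\R)$.

The complement of the twelve hypersurfaces has six components. Each of them is made of two pieces glued along a connected hypersurface, so its first homology group is generated by those of the two pieces. Thus every element of the kernel $N$ vanishes in $H_1(M,\R)$. It follows that $H_1(M,\R)$ is isomorphic to the first homology group of the dual graph, whose dimension is $12-6+1=7$. This proves (2).\qed

\section{The case of the $C^1$-topology}\label{s.C1}

In this section $(M,\omega)$ is arbitrary and $N\ne G$ is a normal subgroup. Say that a point $z$, with a lift $\tilde z$, has {\it essential returns} for $f$ if for every neighborhood $\tilde U$ of $\tilde z$ there exist $q\ge1$ and $T\in G\setminus N$ such that $\tilde f^q(\tilde U)\cap T(\tilde U)\ne\emptyset$. This does not depend on the choice of $\tilde z$.

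\begin{lemma}\label{l.returns}
Every $f\in\mathcal G$ has a non periodic point with essential returns.
\end{lemma}

\begin{proof}
Let $\hat f$ be the map induced by $\tilde f$ on $\hat M=\tilde M/N$. Let $\hat M'$ be the set of points of $\hat M$ that project onto non periodic points. By (G1) its complement is countable. As $\dim M\ge2$, the set $\hat M'$ is connected. Let $\hat O$ be an orbit of $\hat f$ that projects onto a dense orbit of $f$.

Suppose that the lemma is false. Then every non periodic point has an evenly covered open neighborhood $U$ such that no orbit of $\hat f$ meets two different sheets above $U$. So $\hat O$ meets exactly one of these sheets, and it is dense in that sheet. It follows that the closure of $\hat O$ meets $\hat M'$ in an open and closed subset that contains exactly one point of each fiber. This is impossible, because $\hat M'$ is connected and the covering is not trivial.
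\end{proof}

Pugh's closing lemma closes a subsegment of a returning orbit, whose class may belong to $N$. To control the class, we use several jumps and Hayashi's shortcuts \cite{Hay}, following the way in which Abdenur and Crovisier \cite{AC} control the period. A shortcut splits a closed pseudo-orbit into two, and one of the two still has its class outside $N$.

\begin{proposition}\label{p.closing}
Suppose that $f\in\Ham^1_\omega(M)$ has a non periodic point $z$ with essential returns. Then every neighborhood $\mathcal U$ of $f$ contains a map having a periodic orbit with class outside $N$.
\end{proposition}

\begin{proof}
The Whitney decomposition of a bounded open set $V\subset\R^{2n}$ covers it by cubes $C$ with disjoint interiors, called {\it tiles}, such that $\frac32C\subset V$. For every tile $C$, there are at most $p_0$ tiles $C'$ such that $\frac32C'$ meets $\frac32C$, where $p_0$ depends only on $n$. Let $L,\rho$ be given by Lemma \ref{l.elementary}, and choose $\eta$ such that
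$$2p_0(L+1)^{2p_0}\eta<1 .$$
Lemma \ref{l.pugh} gives an integer $\ell$ and a chart at $z$. In this chart, choose an open cube $V$ such that:
\begin{itemize}
\item $z$ lies in the interior of a tile of $V$;
\item the sets $V,f(V),\dots,f^\ell(V)$ are pairwise disjoint and have diameter smaller than $\rho$.
\end{itemize}
Assign to each point of $V$ one tile that contains it, and fix a lift $\tilde V$ of $V$.

A {\it cycle} is a sequence of pairs $(a^i,b^i)\in V\times V$, $i\in\Z/s\Z$, such that $a^{i+1}$ is the first return of $b^i$ to $V$. Lift the orbit segment from $b^i$ to $a^{i+1}$ to an orbit segment of $\tilde f$ that starts in $\tilde V$. It ends in $T_i(\tilde V)$ for some $T_i\in G$. The cycle is {\it essential} if $T_1\cdots T_s\notin N$. As $N$ is normal, this condition is invariant under cyclic permutation.

If $i\neq j$, replacing the pairs $(a^i,b^i)$, $(a^j,b^j)$ by $(a^i,b^j)$, $(a^j,b^i)$ splits the cycle into two shorter ones. Their products are $T_i\cdots T_{j-1}$ and $T_j\cdots T_{i-1}$. If the original cycle is essential, then at least one of the two new cycles is essential. The {\it shortcut} at $i,j$ consists of keeping such a cycle.

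\smallskip
{\it First shortcuts.} An essential return to the tile of $z$ gives an essential cycle in which $a^i$ and $b^i$ have the same tile for every $i$; indeed $a^i=b^i$ for all indices but one. Shortcuts between pairs that have the same tile preserve this property. So we can assume moreover that the tiles $C_i$ of the different pairs are distinct.

For each $i$, Lemma \ref{l.pugh} gives a sequence $a_0^i=a^i,\dots,a_\ell^i=f^\ell(b^i)$. We call $(x,y)=(a_k^i,f^{-1}(a_{k+1}^i))$ a {\it jump of level} $k$. Its {\it length} is $\mathrm{dist}(x,y)$. Its {\it ball} is the closed ball $B(x,L\,\mathrm{dist}(x,y))$, which may be a single point. The jumps obtained at this stage are the {\it initial jumps}, and each of them has a tile $C_i$.

\smallskip
{\it Second shortcuts.} Suppose that the balls of two jumps of the same level $k$, with indices $i\ne j$, intersect. Perform the shortcut at $i,j$. Exchanging the indices if necessary, we can assume that the pair $(a^i,b^j)$ is kept. We attach to it the sequence
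$$a_0^i,\dots,a_k^i,a_{k+1}^j,\dots,a_\ell^j .$$
Only its jump of level $k$ is new. We define the {\it ancestors} of this new jump to be those of the two jumps that it replaces, an initial jump being its own unique ancestor. Distinct jumps have disjoint sets of ancestors, and the endpoints of a jump are endpoints of its ancestors. Each shortcut decreases $s$. So, after finitely many steps, we get an essential cycle in which the balls of any given level are pairwise disjoint.

We claim that, throughout the process, every jump of level $k$ has at most $p_0$ ancestors and that its ball is contained in $f^k(V)$.

For a jump with $p$ ancestors, let $D$ be the diameter of the set of endpoints of the ancestors, and let $\Lambda$ be the sum of their lengths. The length of the jump is at most $D$. When two jumps are merged their balls intersect, so $D\le(L+1)(D_1+D_2)$. By induction, $D\le(L+1)^{p-1}\Lambda$.

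Suppose that $p\le2p_0$. Among the tiles of the ancestors, let $C$ be one for which $\Delta_k(C)$ is largest. Then $\Lambda\le p\,\eta\,\Delta_k(C)$, and so
$$(L+1)D<\Delta_k(C).$$
One of the endpoints lies in $f^k(\frac54C)$. Therefore the endpoints of all the ancestors, and the ball of the jump, lie in $f^k(\frac32C)\subset f^k(V)$. In particular, $\frac54C'$ meets $\frac32C$ for the tile $C'$ of every ancestor. These tiles are distinct, so $p\le p_0$.

An initial jump has one ancestor, and merging two jumps with at most $p_0$ ancestors gives at most $2p_0$ ancestors. So the claim follows by induction.

\smallskip
{\it The perturbation.} By the claim, all the balls of the final cycle are pairwise disjoint, and their radii are smaller than $\rho$. Let $h$ be given by Lemma \ref{l.elementary}(1), and set $f'=f\circ h\in\mathcal U$. Then $f'(a_k^i)=a_{k+1}^i$ for $0\le k<\ell$. The $f$-orbit of $a_\ell^i$ avoids $V\cup\dots\cup f^{\ell-1}(V)$ until it reaches $a_0^{i+1}$, so this segment is also an orbit segment of $f'$. We obtain a periodic orbit of $f'$.

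The canonical lift of $h$ preserves every set $\tilde f^k(T(\tilde V))$, $0\le k<\ell$, $T\in G$. So the class of this orbit is $T_1\cdots T_s\notin N$.
\end{proof}

\begin{lemma}\label{l.hyperbolic}
If $f\in\Ham^1_\omega(M)$ has a periodic orbit with class outside $N$, then $f$ is a limit of maps having a hyperbolic periodic orbit with class outside $N$.
\end{lemma}

\begin{proof}
Let $x$ be a point of the orbit, $q$ its period and $T$ its class. For every large prime $m$ we have $T^m\notin N$. Approximate $Df^q(x)$ by a symplectic matrix with simple eigenvalues, and then change slightly the angle of rotation in each elliptic plane. We get a matrix $B$ whose eigenvalues of modulus one are primitive $m$-th roots of unity, for such a prime $m$. By Lemma \ref{l.elementary}(2), we can assume that $f^q=B$ near $x$.

If $B$ is hyperbolic, we are done. Otherwise, take $x'\ne x$ close to $x$ in the central space of $B$. It has period $mq$ and class $T^m$. Its derivative $B^m$ is the direct sum of the identity and of a hyperbolic matrix, so it is a limit of hyperbolic symplectic matrices. We conclude by applying Lemma \ref{l.elementary}(2) at $x'$.
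\end{proof}

\begin{proof}[Proof of Theorem \ref{t.C1}]
Let $\mathcal O_N$ be the set of maps having a hyperbolic periodic orbit $O$, with class $T\notin N$, that has a transverse homoclinic point. This set is open. By Lemma \ref{l.returns}, Proposition \ref{p.closing} and Lemma \ref{l.hyperbolic}, the open set of maps having a hyperbolic periodic orbit with class outside $N$ is dense. By (G2), its intersection with $\mathcal G$ is contained in $\mathcal O_N$. So $\mathcal O_N$ is dense.

Let $f\in\mathcal O_N$. For every large $k$, the Birkhoff--Smale theorem gives a hyperbolic periodic orbit that makes $k$ turns near $O$ and follows the homoclinic orbit once. These orbits are distinct. Their classes have the form $T^kT'$, where $T'$ does not depend on $k$. Two consecutive terms of this sequence cannot both belong to $N$. This proves (1).

The group $H_1(M,\Z)$ has countably many proper subgroups. Apply (1) to their preimages in $G$. We find that, for $f$ in a residual set, the homology classes of the hyperbolic periodic orbits generate $H_1(M,\Z)$. Finitely many of these orbits suffice, so the property is open. The rotation set is then a convex set that contains $0$ and spans $H_1(M,\R)$, so it has non empty interior. This proves (2).
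\end{proof}

\begin{proof}[Proof of Corollary \ref{c.surface}]
We use two properties of a generic $f\in\Ham^1_\omega(S)$ (see \cite{LS1} and \cite[Sections 1.2 and 2.3]{LS2}):
\begin{itemize}
\item $f$ has a contractible hyperbolic fixed point $z$;
\item if a hyperbolic periodic point $x$ lies in the closure of $W^u(z)$, then $W^s(x)$ meets $W^u(z)$ and $W^u(x)$ meets $W^s(z)$.
\end{itemize}
We also assume that $f$ belongs to $\mathcal G$ and satisfies Theorem \ref{t.C1}(2). Then the second property applies to every hyperbolic periodic point, and the intersections are transverse.

Fix a lift $\tilde z$ of $z$. Let $\mathcal S$ be the set of $T\in G$ such that $W^u(\tilde z)$ meets $T(W^s(\tilde z))$. By the inclination lemma, $\mathcal S$ is a semigroup. We first show that the group $G_0$ generated by $\mathcal S$ is $G$.

Let $x$ be a hyperbolic periodic point of period $q$. Choose a lift $\tilde x$ such that $W^s(\tilde x)$ meets $W^u(\tilde z)$, and $T'\in G$ such that $W^u(\tilde x)$ meets $T'(W^s(\tilde z))$. Write $\tilde f^q(\tilde x)=T(\tilde x)$. The inclination lemma, applied to $T^{-1}\circ\tilde f^q$, shows that $T^{-k}(W^u(\tilde z))$ meets $T'(W^s(\tilde z))$ for every large $k$. So $T^kT'\in\mathcal S$ for every large $k$, and $T\in G_0$. By Theorem \ref{t.C1}(2), $G_0$ projects onto $H_1(S,\Z)$.

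Let $X$ be the union of a compact arc of $W^u(z)$ and a compact arc of $W^s(z)$, both containing $z$. It is a finite connected graph. Its fundamental group is generated by the loops that follow the unstable arc from $z$ to an intersection point and come back along the stable arc. So the image of $\pi_1(X)$ is contained in $G_0$.

If the arcs are long enough, then $H_1(X,\Z)\to H_1(S,\Z)$ is onto. A regular neighborhood of $X$ then has the same genus as $S$, so its complement is a union of disks. Hence $\pi_1(X)\to\pi_1(S)$ is onto, and $G_0=G$.

To conclude, it is enough to consider a covering $S'=\tilde S/G'$, where $G'$ is normal of finite index. The image of $\mathcal S$ in the finite group $G/G'$ is a semigroup that generates it, so it is the whole group. Thus all the lifts of $z$ to $S'$ are homoclinically related. Their common homoclinic class contains every lift of every transverse homoclinic point of $z$. By (G2), it is equal to $S'$. A homoclinic class contains a dense orbit, so the corollary is proved.
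\end{proof}

\end{document}
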